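\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\bbC}{\mathbb C}\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}\newcommand{\bbD}{\mathbb D}
\newcommand{\bbP}{\mathbb P}
\newcommand{\calO}{\mathcal O}\newcommand{\calP}{\mathcal P}
\newcommand{\calE}{\mathcal E}\newcommand{\calG}{\mathcal G}
\newcommand{\calA}{\mathcal A}
\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\id}{id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title[Fundamental groups of Fourier--Mukai partners]
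{Fundamental groups of Fourier--Mukai partners via the support of the kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper studies how the fundamental group of a smooth complex projective variety changes under a derived equivalence. Our main result shows that, in every dimension, the fundamental groups of derived equivalent varieties become isomorphic after each is divided by a finitely generated virtually abelian normal subgroup. If one divides only by the commutator subgroups of these subgroups, the quotients are commensurable up to finite kernels. It follows that the derived category determines the fundamental group modulo its amenable radical, its Malcev completion, whether it is virtually abelian, and all pencils over hyperbolic orbifold curves.
\end{abstract}
\maketitle

\section{Introduction}

Two smooth complex projective varieties are called Fourier--Mukai partners if their bounded derived categories of coherent sheaves are equivalent. A basic problem is to decide how much topology such varieties share. For cohomology, the guiding conjecture is that their Hodge numbers agree; see \cite{A26a,A26b} for recent progress. For the fundamental group, the direct analogue is false: a simply connected Calabi--Yau threefold can have a partner that is not simply connected \cite{Ba09,Sc12}. In the positive direction, Popa and Schnell \cite{PS11} proved that the rank of the abelianization is a derived invariant, and Lombardi \cite{L22} proved the same for fibrations onto curves of genus at least two. This leaves the question of how different the fundamental groups of two partners can be. For instance, can one of them be trivial while the other contains a free group of rank two?

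In this paper, we show that the difference is always confined to virtually abelian normal subgroups. No assumption is made on the dimension, the canonical class or the Albanese map. The following two subsections describe the construction and the results.

\subsection{The fibrations defined by a kernel}
Let $\Phi:D^b(X)\to D^b(Y)$ be an equivalence, and let $Z\subset X\times Y$ be the support of its kernel. The fibres of $Z$ over $Y$ are connected subsets of $X$. Passing to the quotient by chains of these subsets, we obtain dense open subsets $U\subset X$, $V\subset Y$ and smooth projective morphisms
\[
U\xrightarrow{\ f\ }B\xleftarrow{\ g\ }V
\]
whose fibres have numerically trivial canonical class. The fundamental groups of the fibres map onto virtually abelian normal subgroups $R_X\subset\pi_1(X)$ and $R_Y\subset\pi_1(Y)$.

Both $\pi_1(X)/R_X$ and $\pi_1(Y)/R_Y$ are quotients of $\pi_1(B)$. The relations defining them come from the degenerate fibres, and depend on the multiplicities of their components. The main step is to show that the two sets of relations are equivalent.

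\subsection{Fundamental groups and derived equivalence}
By a $\Gamma$-lattice we mean a free abelian group of finite rank with an action of the group $\Gamma$. Our main theorem is the following.

\begin{thm}[Theorems \ref{thm:quotient}, \ref{thm:main}]\label{thm:intro}
Let $X$ and $Y$ be connected smooth complex projective varieties with $D^b(X)\cong D^b(Y)$. There are a group $\Gamma$, a $\Gamma$-lattice $\Lambda$ and homomorphisms
\[
\pi_1(X)\xrightarrow{\ \psi_X\ }\Lambda\rtimes\Gamma\xleftarrow{\ \psi_Y\ }\pi_1(Y)
\]
with the following properties.
\begin{enumerate}
\item The induced maps to $\Gamma$ are surjective, and their kernels $R_X$ and $R_Y$ are finitely generated and virtually abelian.
\item The images of $\psi_X$ and $\psi_Y$ have finite index. Their kernels contain $[R_X,R_X]$ and $[R_Y,R_Y]$, respectively, as subgroups of finite index.
\end{enumerate}
\end{thm}

The subgroups in (1) cannot be taken to be finite. A counterexample is given by the Poincar\'e line bundle for the root and weight lattices of type $A_2$ (Example~\ref{ex:A2}). Theorem~\ref{thm:intro} and its proof have the following consequences.

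\begin{thm}[Corollaries \ref{cor:radical}--\ref{cor:albanese}]\label{thm:applications}
Let $X$ and $Y$ be as above.
\begin{enumerate}
\item The quotients of $\pi_1(X)$ and $\pi_1(Y)$ by their amenable radicals are isomorphic. If neither group has a nontrivial virtually abelian normal subgroup, then $\pi_1(X)\cong\pi_1(Y)$.
\item The rational Malcev completions of $\pi_1(X)$ and $\pi_1(Y)$ are isomorphic.
\item If $\pi_1(X)$ is virtually nilpotent, or virtually abelian, then so is $\pi_1(Y)$.
\item The pencils on $X$ and on $Y$ with hyperbolic orbifold base are in bijection. Corresponding pencils have the same base curve and the same multiplicities.
\item If $X$ has maximal Albanese dimension, then $\pi_1(X)$ and $\pi_1(Y)$ are commensurable up to finite kernels.
\end{enumerate}
\end{thm}

Part (2) extends the invariance of the first Betti number \cite{PS11} to the whole rational lower central series. Part (4) extends the theorem of \cite{L22} by keeping track of the multiple fibres, and by allowing base curves of genus zero and one.

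The study of an equivalence through the support of its kernel is due to Kawamata \cite{Ka02}, and Toda \cite{T06} applied it to pluricanonical linear systems. To obtain a fibration without a linear system, we use the quotient theorem of Campana \cite{C81}. The multiplicities are controlled by the identity
\[
\chi(\Phi(\calO_X),\Phi(\calO_x))=1,
\]
together with a divisibility property of Euler characteristics due to Esnault, Levine and Wittenberg \cite{ELW15}. For Theorem~\ref{thm:intro}(2) we use the theorem of Popa and Schnell over a function field, in the form proved by Achter, Casalaina-Martin, Honigs and Vial \cite{Ho18}.

We do not prove that $\pi_1(X)$ and $\pi_1(Y)$ are always commensurable up to finite kernels. By Theorem~\ref{thm:intro}, this holds when $[R_X,R_X]$ and $[R_Y,R_Y]$ are finite. The remaining case includes the question of whether a simply connected Calabi--Yau variety can have a partner with infinite fundamental group, which we leave open.

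\subsection*{Organization}
In \S~\ref{sec:support} we construct the two fibrations. In \S~\ref{sec:quotient} we compare their degenerate fibres and prove Theorem~\ref{thm:intro}(1). In \S~\ref{sec:albanese} we compare the Albanese varieties of their smooth fibres and prove Theorem~\ref{thm:intro}(2). In \S~\ref{sec:further} we deduce Theorem~\ref{thm:applications} and give the example.

\section{The support of the kernel}\label{sec:support}
In this section we recall some facts about Fourier--Mukai kernels, and attach to an equivalence a pair of fibrations with a common base.

\subsection{Fourier--Mukai kernels}
Throughout, $X$ and $Y$ are connected smooth complex projective varieties, and $\Phi:D^b(X)\to D^b(Y)$ is an exact $\bbC$-linear equivalence. Pull-backs, tensor products and duals of complexes are derived. By Orlov's theorem \cite{O97}, the functor $\Phi$ has a kernel $\calP\in D^b(X\times Y)$. Let $Z$ be the support of $\calP$ with its reduced structure, and let $p:Z\to X$ and $q:Z\to Y$ be the projections. We write $Z^y=p(q^{-1}(y))$ for $y\in Y$.

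The following properties are standard; see \cite[\S\S~4.1, 5.1, 6.1]{Hu06}.

\begin{lemma}\label{lem:kernel}
\begin{enumerate}
\item The varieties $X$ and $Y$ have the same dimension $n$. The inverse of $\Phi$ has kernel $\calP'=\calP^\vee\otimes\mathrm{pr}_X^*\omega_X[n]$, whose support is again $Z$.
\item The maps $p$ and $q$ are surjective and have connected fibres.
\item For every integral projective curve $C\subset Z$, we have $K_X\cdot p_*C=K_Y\cdot q_*C$.
\end{enumerate}
\end{lemma}

\subsection{Quotients by chains}
\begin{definition}
A \emph{fibration} of $X$ is a smooth projective surjective morphism $f:U\to B$ with connected fibres, where $U\subset X$ is open and dense, and $B$ is a smooth connected affine variety. To \emph{shrink} $B$ is to replace it by a dense affine open subset, and $U$ by the preimage of this subset.
\end{definition}

We allow the base, or the fibres, to be points. We will use the following theorem of Campana \cite{C81}; see \cite[Theorem IV.4.16]{Ko96} for the algebraic version.

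\begin{theorem}\label{thm:campana}
Let $W$ be a normal complex projective variety, $S$ a projective variety, and $I\subset W\times S$ a closed subset whose fibres $I^s\subset W$ are connected. Consider the smallest equivalence relation on $W$ for which each $I^s$ lies in one class. Then there is a proper morphism from a dense open subset of $W$ onto a variety, whose very general fibres are equivalence classes.
\end{theorem}

\subsection{The two fibrations}
\begin{prop}\label{prop:fibrations}
There are fibrations $f:U\to B$ of $X$ and $g:V\to B$ of $Y$ such that
\begin{enumerate}
\item $Z\cap(U\times Y)=Z\cap(X\times V)\subset U\times_BV$;
\item the fibres of $f$ and $g$ have numerically trivial canonical class.
\end{enumerate}
\end{prop}

\begin{proof}
(1). Apply Theorem~\ref{thm:campana} to $Z\subset X\times Y$. By generic smoothness, we obtain a fibration $f:U\to B$ whose very general fibres are equivalence classes.

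The set $\Sigma$ of those $y\in Y$ for which $Z^y$ meets $U$, but does not lie in a fibre of $f$, is constructible. Hence $f(U\cap p(q^{-1}\Sigma))$ is a constructible subset of $B$. It misses the very general points, so it is not dense. After shrinking $B$, every $Z^y$ that meets $U$ lies in a fibre of $f$. Therefore
\[
V:=q(p^{-1}U)=Y\setminus q\big(p^{-1}(X\setminus U)\big)
\]
is a nonempty open subset of $Y$, and $p^{-1}U=q^{-1}V$. Denote the latter set by $Z^\circ$.

The image of the map $Z^\circ\to V\times B$, $(x,y)\mapsto(y,f(x))$, is closed, and it is proper and bijective over $V$. Since $V$ is normal, this image is the graph of a morphism $g:V\to B$, and $gq=fp$ on $Z^\circ$. The map $fp$ is proper and surjective with connected fibres. Since $q:Z^\circ\to V$ is surjective, $g$ has the same properties. After shrinking $B$ once more, $g$ is smooth.

(2). Let $W\subset X$ be a closed subset such that $K_X$ has degree zero on all curves in $W$. Every curve in $q(p^{-1}W)$ is the image of a curve in $p^{-1}W$, so $K_Y$ has degree zero on it by Lemma~\ref{lem:kernel}(3). The same holds with $X$ and $Y$ exchanged.

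Now let $b\in B$ be very general, choose $x\in f^{-1}(b)$, and define closed subsets
\[
W_0=\{x\},\qquad W_i'=q(p^{-1}W_i),\qquad W_{i+1}=p(q^{-1}W_i').
\]
By induction, $K_X$ is numerically trivial on each $W_i$, and $K_Y$ on each $W_i'$. The union of the $W_i$ is the class of $x$, which is the irreducible variety $f^{-1}(b)$. As $\bbC$ is uncountable, $W_i=f^{-1}(b)$ for some $i$, and then $W_i'=g^{-1}(b)$. By adjunction, these two fibres have vanishing rational first Chern class. This condition is constant in a smooth projective family.
\end{proof}

We fix these fibrations from now on, and denote by $F_X$ and $F_Y$ their fibres over a base point of $B$. By the Beauville--Bogomolov theorem \cite{Be83}, each of $F_X$ and $F_Y$ has a finite \'etale cover which is the product of an abelian variety and a simply connected variety. In particular, $\pi_1(F_X)$ and $\pi_1(F_Y)$ are finitely generated and virtually abelian.

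\section{The common quotient}\label{sec:quotient}
In this section we define the group $\Gamma$ and prove the first part of Theorem~\ref{thm:intro}.

\subsection{The groups of a fibration}\label{subsec:groups}
Let $f:U\to B$ be any fibration of $X$, with fibre $F$. It is a topological fibre bundle, so the sequence
\[
\pi_1(F)\to\pi_1(U)\to\pi_1(B)\to1
\]
is exact. Moreover, $\pi_1(U)\to\pi_1(X)$ is surjective.

\begin{definition}
Let $R_f\subset\pi_1(X)$ be the image of $\pi_1(F)$, and let $N_f\subset\pi_1(B)$ be the image of $\ker(\pi_1(U)\to\pi_1(X))$. Both subgroups are normal, and we put
\[
\Gamma_f=\pi_1(X)/R_f=\pi_1(B)/N_f.
\]
\end{definition}

Since $N_f$ is normal, it makes sense to say that a free loop belongs to it.

\begin{lemma}\label{lem:generators}
The group $N_f$ is normally generated by the loops $f\iota\gamma$, where $\iota:C\to X$ is a morphism from a smooth connected projective curve whose image meets $U$, and $\gamma$ is a small circle around a point $c\in C$.
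\end{lemma}

\begin{proof}
Each loop $\iota\gamma$ lies in $U$ and is contractible in $X$. Conversely, the kernel of $\pi_1(U)\to\pi_1(X)$ is normally generated by the meridians of the divisorial components of $X\setminus U$. A general complete intersection curve meets each such component transversally at a smooth point of $X\setminus U$. So each meridian is freely homotopic to some $\iota\gamma$.
\end{proof}

For the fibrations of Proposition~\ref{prop:fibrations}, we write $R_X=R_f$ and $R_Y=R_g$. These groups are finitely generated and virtually abelian. The main result of this section is the following.

\begin{theorem}\label{thm:quotient}
We have $N_f=N_g$. Hence $\pi_1(X)/R_X\cong\pi_1(Y)/R_Y$.
\end{theorem}

The proof is given in \S~\ref{subsec:proof}. We denote the common quotient by $\Gamma$.

\subsection{Multiple fibres and Euler characteristics}
The rank of a bounded complex of coherent sheaves on a curve is the alternating sum of the ranks of its cohomology sheaves. The next lemma is a special case of a result of \cite{ELW15}. We include its short proof.

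\begin{lemma}\label{lem:divisible}
Let $h:T\to C$ be a surjective morphism from a smooth connected projective variety to a smooth curve. Suppose that $h^*c=mD$ for a point $c\in C$, a positive integer $m$ and a divisor $D$. Then $m$ divides the rank of $Rh_*\calG$ for every coherent sheaf $\calG$ on $T$.
\end{lemma}

\begin{proof}
By the projection formula, the rank is $\chi(T,\calG\otimes\calO_{mD})$. We have $[D]^2=0$ in $H^4(T,\bbQ)$, because $m[D]$ is pulled back from a curve. Therefore
\[
\ch(\calO_{mD})=1-e^{-m[D]}=m[D]=m\ch(\calO_D).
\]
By the Riemann--Roch theorem, the rank equals $m\,\chi(T,\calG\otimes\calO_D)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:quotient}}\label{subsec:proof}
The inverse of $\Phi$ has the same support, so it suffices to show that $N_f\subset N_g$. Let $\iota:C\to X$, $c$ and $\gamma$ be as in Lemma~\ref{lem:generators}. We must show that $f\iota\gamma$ belongs to $N_g$.

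Put $C^\circ=\iota^{-1}(U)$ and $T^\circ=C^\circ\times_BV$. This is a smooth connected closed subvariety of $C^\circ\times Y$. Resolving the singularities of its closure in $C\times Y$, we obtain a smooth projective variety $T$ and morphisms
\[
h:T\to C,\qquad r:T\to Y,
\]
such that $h^{-1}(C^\circ)=T^\circ$, and $gr=f\iota h$ on $T^\circ$. Write $h^*c=\sum_im_iD_i$ with distinct prime divisors $D_i$, and let $m$ be the greatest common divisor of the $m_i$.

Let $\delta_i$ be the boundary of a small disc in $T$ transversal to $D_i$ at a general point. The loop $r\delta_i$ lies in $V$ and is contractible in $Y$, so $gr\delta_i$ belongs to $N_g$. On the other hand, $h\delta_i$ winds $m_i$ times around $c$, so $gr\delta_i$ is freely homotopic to $(f\iota\gamma)^{m_i}$. Thus the order of $f\iota\gamma$ in $\pi_1(B)/N_g$ divides every $m_i$. It remains to prove that $m=1$.

Consider the perfect complex
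\[
\calE=(\iota\times\id)^*\calP\otimes\mathrm{pr}_Y^*\Phi(\calO_X)^\vee
\]
on $C^\circ\times Y$. Its restriction to $\{t\}\times Y$ is $\Phi(\calO_{\iota(t)})\otimes\Phi(\calO_X)^\vee$. Hence its derived direct image on $C^\circ$ has rank
\begin{equation}\label{eq:one}
\chi\big(\Phi(\calO_X),\Phi(\calO_{\iota(t)})\big)=\chi(\calO_X,\calO_{\iota(t)})=1.
\end{equation}
By Proposition~\ref{prop:fibrations}(1), the cohomology sheaves of $\calE$ are set-theoretically supported on $T^\circ$. The powers of the ideal of $T^\circ$ define finite filtrations on them, whose quotients are coherent $\calO_{T^\circ}$-modules. Each quotient extends to a coherent sheaf on $T$. By Lemma~\ref{lem:divisible} and additivity of the rank, $m$ divides the number in \eqref{eq:one}. So $m=1$. \qed

\begin{remark}
The existence of two fibrations with a common base and isomorphic fibres is not sufficient for Theorem~\ref{thm:quotient}. Let $C$ be a hyperelliptic curve of genus at least two, and let $\bbZ/2$ act on $E\times C$ by a translation of the elliptic curve $E$ and the hyperelliptic involution. The quotient and $E\times\bbP^1$ both fibre over $\bbP^1$ with general fibre $E$. The fundamental group of the first contains $\pi_1(C)$, while that of the second is $\bbZ^2$. Equation~\eqref{eq:one} is what excludes such a change of multiplicities.
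\end{remark}

\section{The Albanese varieties of the fibres}\label{sec:albanese}
In this section we compare the abelianizations of $R_X$ and $R_Y$, together with the extensions of $\Gamma$ that they define.

\subsection{The generic fibres}
Let $k=\bbC(B)$, and let $U_k$ and $V_k$ be the generic fibres of $f$ and $g$. They are smooth, projective and geometrically connected over $k$.

\begin{lemma}\label{lem:generic}
There is an exact $k$-linear equivalence $D^b(U_k)\cong D^b(V_k)$.
\end{lemma}

\begin{proof}
Let $\calP^\circ$ and $\calP'^\circ$ be the restrictions of $\calP$ and $\calP'$ to $U\times V$. Their support $Z^\circ$ is proper over $U$ and over $V$. By Proposition~\ref{prop:fibrations}(1), their two convolutions are restrictions of the convolutions of $\calP$ and $\calP'$, so they are the structure sheaves of the diagonals. Thus $\calP^\circ$ defines an equivalence $\Phi^\circ:D^b(U)\to D^b(V)$.

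Applying $\calP^\circ$ in the opposite direction to the first factor of $V\times V$, we also obtain an equivalence $D^b(V\times V)\to D^b(U\times V)$. It is linear over the functions on the second factor, and it sends $\calO_\Delta$ to $\calP^\circ$. Therefore
\[
\End(\calP^\circ)=H^0(V,\calO_V).
\]
So for $a\in H^0(B,\calO_B)$, multiplication by $f^*a$ on $\calP^\circ$ equals multiplication by some function $a'$ on $V$. Restricting to a point $(x,y)\in Z^\circ$, we find $a'(y)=a(f(x))=a(g(y))$. Hence $a'=g^*a$, and $\Phi^\circ$ is linear over $H^0(B,\calO_B)$.

The category $D^b(U_k)$ is the Verdier quotient of $D^b(U)$ by the objects that are annihilated by a nonzero element of $H^0(B,\calO_B)$, and similarly for $V$. So $\Phi^\circ$ induces the required equivalence.
\end{proof}

\begin{prop}\label{prop:H1}
The $\bbQ[\pi_1(B)]$-modules $H_1(F_X,\bbQ)$ and $H_1(F_Y,\bbQ)$ are isomorphic.
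\end{prop}

\begin{proof}
Derived equivalent smooth projective varieties over a field have reduced Picard varieties that are isogenous over this field \cite[Appendix]{Ho18}. By Lemma~\ref{lem:generic}, there is a $k$-isogeny $\Pic^0(U_k)\to\Pic^0(V_k)$. It extends to an isogeny of abelian schemes over a dense open subset $B'\subset B$. Hence $R^1f_*\bbQ\cong R^1g_*\bbQ$ on $B'$. The claim follows since $\pi_1(B')\to\pi_1(B)$ is surjective.
\end{proof}

\subsection{A splitting}
Here $f:U\to B$ is again an arbitrary fibration of $X$, with fibre $F$. Let
\[
M_f=H_1(F,\bbQ)_{N_f}
\]
be the space of coinvariants, which is a $\bbQ[\Gamma_f]$-module. The proof below uses a multisection to map a family to its Albanese scheme. This is a standard device in the study of projective groups; compare \cite{AN99}.

\begin{prop}\label{prop:splitting}
The module $M_f$ is semisimple. There is a homomorphism $\psi:\pi_1(X)\to M_f\rtimes\Gamma_f$ that lifts the quotient map to $\Gamma_f$ and induces an isomorphism $R_f^{\ab}\otimes\bbQ\to M_f$.
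\end{prop}

\begin{proof}
Shrinking $B$ does not change $R_f$, $\Gamma_f$ or $M_f$. So we may assume that there is a closed subvariety $S\subset U$ that is finite \'etale over $B$, of degree $d>0$.

By Deligne's theorem, $H=H_1(F,\bbQ)$ is a semisimple $\pi_1(B)$-module, and the centre of its endomorphism algebra acts by morphisms of Hodge structures \cite[4.2.6, 4.2.8]{De71}. Since $N_f$ is normal, on a simple summand of $H$ it either acts trivially or has no coinvariants. Thus $M_f$ is a sum of isotypic components of $H$. It is semisimple, and it is cut out by a central idempotent. Consequently, the image $\Lambda_0$ of $H_1(F,\bbZ)$ in $M_f$ underlies a polarizable variation of Hodge structure of type $(-1,0),(0,-1)$. Such variations on $B$ are equivalent to abelian schemes over $B$ \cite[4.4.3]{De71}. We obtain a quotient $\calA\to B$ of the Albanese scheme of $f$, whose fibre has first homology $\Lambda_0$.

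Let $\beta:U\to\calA$ send $x$ to the image of the zero-cycle $d\cdot x-S_{f(x)}$, which has degree zero. The zero section identifies $\pi_1(\calA)$ with $\Lambda_0\rtimes\pi_1(B)$. So $\beta$ gives a homomorphism
\begin{equation}\label{eq:beta}
\pi_1(U)\to\Lambda_0\rtimes\pi_1(B)\to M_f\rtimes\Gamma_f,
\end{equation}
whose restriction to $\pi_1(F)$ is $d$ times the natural map to $M_f$.

We claim that \eqref{eq:beta} factors through $\pi_1(X)$. As in Lemma~\ref{lem:generators}, it suffices to consider a loop $\iota\gamma$ around a point $c$ of a curve $C$. The pull-back of $\calA$ to $\iota^{-1}(U)$ has trivial monodromy around $c$, because $f\iota\gamma$ belongs to $N_f$. By the N\'eron--Ogg--Shafarevich criterion, it extends to an abelian scheme across $c$. The section $\beta\iota$ extends as well, by properness. Over a small disc around $c$, this abelian scheme is a topologically trivial torus bundle, and any two of its sections are homotopic. Hence $\beta\iota\gamma$ is freely homotopic in $\calA$ to the loop over $f\iota\gamma$ in the zero section. The latter has trivial image in $M_f\rtimes\Gamma_f$. This proves the claim and defines $\psi$.

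Finally, the conjugation action of $\pi_1(X)$ on $R_f^{\ab}$ factors through $\Gamma_f$. So the surjection $H\to R_f^{\ab}\otimes\bbQ$ factors through $M_f$. The composite
\[
M_f\twoheadrightarrow R_f^{\ab}\otimes\bbQ\xrightarrow{\ \psi\ }M_f
\]
is multiplication by $d$. Therefore both maps are isomorphisms.
\end{proof}

\subsection{Main theorem}
We can now complete the proof of Theorem~\ref{thm:intro}.

\begin{theorem}\label{thm:main}
There are a $\Gamma$-lattice $\Lambda$ and homomorphisms $\psi_X$, $\psi_Y$ from $\pi_1(X)$, $\pi_1(Y)$ to $\Lambda\rtimes\Gamma$, which lift the quotient maps to $\Gamma$ and have images of finite index. The kernel of $\psi_X$ is the preimage in $R_X$ of the finite group $(R_X^{\ab})_{\mathrm{tors}}$, and similarly for $Y$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:quotient} and Proposition~\ref{prop:H1}, we may identify $M_f$ and $M_g$ with one $\bbQ[\Gamma]$-module $M$. Proposition~\ref{prop:splitting} gives homomorphisms $\psi_X$ and $\psi_Y$ to $M\rtimes\Gamma$ with the stated kernels. Each of their images is finitely generated, surjects onto $\Gamma$, and meets $M$ in a lattice of full rank.

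The image $\Lambda_0$ of $H_1(F_X,\bbZ)$ is a $\Gamma$-stable lattice of full rank in $M$. Choose an integer $l>0$ such that $\Lambda=l^{-1}\Lambda_0$ contains the first coordinates of finite sets of generators of both images. Then both images lie in $\Lambda\rtimes\Gamma$. Their indices are $[\Lambda:\psi_X(R_X)]$ and $[\Lambda:\psi_Y(R_Y)]$, which are finite.
\end{proof}

\section{Applications and an example}\label{sec:further}
In this section we prove Theorem~\ref{thm:applications}, and show that infinite kernels are needed in Theorem~\ref{thm:intro}(1). We keep the notation of the previous sections.

\subsection{Invariants of the fundamental group}
Recall that the amenable radical of a group is its largest amenable normal subgroup.

\begin{corollary}\label{cor:radical}
The quotients of $\pi_1(X)$ and $\pi_1(Y)$ by their amenable radicals are isomorphic. If neither group has a nontrivial virtually abelian normal subgroup, then $\pi_1(X)\cong\pi_1(Y)$.
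\end{corollary}

\begin{proof}
As $R_X$ and $R_Y$ are amenable, both quotients equal the quotient of $\Gamma$ by its amenable radical. Under the second hypothesis, $R_X$ and $R_Y$ are trivial.
\end{proof}

In the next two proofs, we use that a torsion-free nilpotent group which is virtually abelian is abelian.

\begin{corollary}\label{cor:malcev}
The rational Malcev completions of $\pi_1(X)$ and $\pi_1(Y)$ are isomorphic.
\end{corollary}

\begin{proof}
The image of $R_X$ in a torsion-free nilpotent quotient of $\pi_1(X)$ is abelian and torsion-free. So every such quotient factors through the image $G$ of $\psi_X$, and $\pi_1(X)$ has the same Malcev completion as $G$. The inclusion $G\subset\Lambda\rtimes\Gamma$ is a morphism of extensions of $\Gamma$, which on the kernels is an inclusion of lattices of finite index. By the Hochschild--Serre spectral sequence, it is an isomorphism on rational homology. By Stallings' theorem \cite{St65}, it induces an isomorphism of Malcev completions. The same argument applies to $Y$.
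\end{proof}

\begin{corollary}\label{cor:abelian}
If $\pi_1(X)$ is virtually nilpotent, or virtually abelian, then so is $\pi_1(Y)$.
\end{corollary}

\begin{proof}
In both cases, $\Gamma$ is finitely generated and virtually nilpotent, so $\pi_1(Y)$ is virtually polycyclic. A solvable K\"ahler group is virtually nilpotent \cite{AN99,Dz10}. Hence $\pi_1(Y)$ is virtually nilpotent.

Suppose now that $\pi_1(X)$, and hence $\Gamma$, is virtually abelian. Choose a connected finite \'etale cover $Y'\to Y$ such that $\pi_1(Y')$ is torsion-free nilpotent and has abelian image in $\Gamma$. Let $V'$ be the preimage of $V$. The Stein factorization of $V'\to B$ gives a fibration $g'$ of $Y'$ with $R_{g'}=R_Y\cap\pi_1(Y')$. So $R_{g'}$ is torsion-free abelian, and $\Gamma_{g'}$ is abelian. By Proposition~\ref{prop:splitting}, the group $\pi_1(Y')$ embeds in $M_{g'}\rtimes\Gamma_{g'}$, and $M_{g'}\cong R_{g'}\otimes\bbQ$ is a semisimple module. The action on this module is also unipotent, as $\pi_1(Y')$ is nilpotent. It is therefore trivial, and $\pi_1(Y')$ is abelian.
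\end{proof}

\subsection{Orbifold pencils}
A \emph{pencil} on $X$ is a morphism $\varphi:X\to C$ with connected fibres onto a smooth projective curve. Its multiplicity $m_c$ at $c\in C$ is the greatest common divisor of the coefficients of $\varphi^*c$. The pencil is \emph{hyperbolic} if
\[
\deg K_C+\sum_{c\in C}\Big(1-\frac1{m_c}\Big)>0.
\]

\begin{corollary}\label{cor:pencils}
For every smooth projective curve $C$, there is a bijection between the hyperbolic pencils $X\to C$ and the hyperbolic pencils $Y\to C$, which preserves all multiplicities.
\end{corollary}

\begin{proof}
Let $\varphi:X\to C$ be a hyperbolic pencil. Write $C=\bbD/\Pi$, where $\bbD$ is the unit disc and $\Pi$ is a cocompact Fuchsian group with stabilizers of order $m_c$ over $c$. Then $\varphi$ lifts to a holomorphic map from the universal cover of $X$ to $\bbD$, which is equivariant for a surjection $\pi_1(X)\to\Pi$. The group $\Pi$ has no nontrivial virtually abelian normal subgroup, so this surjection factors through $\Gamma$.

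Denote by $X_\Gamma$, $Y_\Gamma$ and $B_\Gamma$ the covers with group $\Gamma$. The lift of $\varphi$ is defined on $X_\Gamma$. On the open subset $U\times_BB_\Gamma$, it is constant along the compact fibres, so it descends to $B_\Gamma$. Its pull-back to $V\times_BB_\Gamma$ is bounded. By the Riemann extension theorem and the maximum principle, it extends to an equivariant holomorphic map $Y_\Gamma\to\bbD$. We obtain a morphism $\varphi':Y\to C$ such that $\varphi'^*c$ is divisible by $m_c$ for every $c$. Moreover,
\[
\varphi|_U=\bar\varphi f,\qquad\varphi'|_V=\bar\varphi g
\]
for one morphism $\bar\varphi:B\to C$.

The field $\bbC(C)$ is algebraically closed in $\bbC(X)$, hence in $\bbC(B)$, which is in turn algebraically closed in $\bbC(Y)$. So $\varphi'$ has connected fibres, and it is a hyperbolic pencil. Applying the construction to $\varphi'$ gives back $\varphi$. Therefore the multiplicities of each pencil divide those of the other.
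\end{proof}

\subsection{Commensurability}
\begin{corollary}\label{cor:albanese}
If $X$ has maximal Albanese dimension, then $\psi_X$ and $\psi_Y$ have finite kernels. Hence $\pi_1(X)$ and $\pi_1(Y)$ are commensurable up to finite kernels.
\end{corollary}

\begin{proof}
Choose the base point of $B$ to be general. Then $F_X$ has maximal Albanese dimension, so $h^{1,0}(F_X)\ge\dim F_X$. The same inequality holds for $F_Y$, by Lemma~\ref{lem:kernel}(1) and Proposition~\ref{prop:H1}. Holomorphic one-forms on these fibres are parallel for a Ricci-flat K\"ahler metric \cite{Be83}. So both fibres have trivial cotangent bundle, and they are abelian varieties. Thus $R_X$ and $R_Y$ are abelian, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{example}\label{ex:A2}
Let $Q\subset P$ be the root and weight lattices of type $A_2$, let $W$ be the Weyl group, and let $E$ be an elliptic curve. The abelian varieties $Q\otimes E$ and $P\otimes E$ are $W$-equivariantly dual. Choose a simply connected smooth projective variety $S$ with a free action of $W$ \cite{Se58}, and put
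\[
X=\big((Q\otimes E)\times S\big)/W,\qquad Y=\big((P\otimes E)\times S\big)/W.
\]
These are dual abelian schemes over $S/W$, so the Poincar\'e line bundle gives an equivalence $D^b(X)\cong D^b(Y)$ \cite{M87}. We have
\[
\pi_1(X)=Q^{\oplus2}\rtimes W,\qquad\pi_1(Y)=P^{\oplus2}\rtimes W.
\]
For $\mu$ running over either lattice, the elements $\mu-s_\alpha(\mu)=\langle\mu,\alpha^\vee\rangle\alpha$ generate $Q$. So the abelianizations are $\bbZ/2$ and $(\bbZ/3)^2\times\bbZ/2$, respectively. Neither group has a nontrivial finite normal subgroup, since $W$ acts faithfully on the lattices. Hence the two groups do not become isomorphic after dividing by finite normal subgroups. They are commensurable, with $\pi_1(X)$ of index $9$ in $\pi_1(Y)$.
\end{example}

\end{document}
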